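\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ran{Ran}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathsf B}
\newcommand{\h}{\mathsf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\kk}{\mathfrak k}
\newcommand{\z}{\mathfrak z}
\newcommand{\uu}{\mathfrak u}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\psu}{\mathfrak{psu}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fW}{\mathfrak W}
\newcommand{\sq}{\mathbin{\square}}

\newtheorem{teo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
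\newtheorem{coro}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[Simple Banach-Lie algebras with an invariant norm]{On the classification of simple Banach-Lie algebras with an invariant norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite dimensional, topologically simple real Banach-Lie algebras that have a norm invariant under the adjoint group. Such an algebra $\g$ determines, up to isomorphism, a simple real $C^*$-algebra $R$ such that $\g$ is a dense ideal of $\psu(R)$, the closed commutator algebra of the skew-adjoint elements of $R$ modulo its center. The ideal is all of $\psu(R)$ exactly when $\ad\g$ is closed in the operator norm. Every infinite dimensional simple $R$ occurs, and every isomorphism between the Lie algebras $\psu(R)$ is induced by a unique $*$-isomorphism. This carries the theorems of Killing-Cartan and Schue from invariant inner products to arbitrary invariant norms.
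\end{abstract}

\maketitle

\setlength{\parindent}{0cm}

\tableofcontents

\section{Introduction}

The compact simple Lie algebras were listed by Killing and Cartan: with five exceptions, they are the commutator algebras of the skew-adjoint matrices over $\R$, $\C$ or $\HH$. In finite dimension, compactness amounts to having an invariant inner product, and equally well to having an invariant norm. In infinite dimension these two conditions part ways. The first one leads to the Hilbert-Lie algebras, classified by Schue \cite{schue1,schue2} (see \cite{cgm,neher} for the nonseparable case). The second one leads to the much larger class of \textit{elliptic} Banach-Lie algebras. These are the Lie algebras of the Banach-Lie groups with a bi-invariant Finsler metric, and they include the compact forms of the classical algebras of de la Harpe \cite{harpe}, the skew-adjoint part of any $C^*$-algebra, and the skew-Hermitian operators of any Banach space; see \cite{beltita,neebcones} for background. To the best of our knowledge, the problem of classifying the simple ones has remained open. The obstacle is that neither an invariant bilinear form nor a root decomposition is given. The closest algebraic theorems all start from a finiteness hypothesis: a finite grading \cite{zelmanov}, finite rank operators or minimal inner ideals \cite{baranov,dfgg}, or local finiteness \cite{bbz}. The corresponding problem for $JB^*$-algebras was solved in \cite{fgr}.

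\smallskip

Here we solve the problem for Lie algebras. For a real $C^*$-algebra $R$ (complex ones included) let $\uu(R)$ be its skew-adjoint part, and put
$$
\su(R)=\overline{[\uu(R),\uu(R)]},\qquad \psu(R)=\su(R)/\textrm{center}.
$$
We prove that \textit{every infinite dimensional simple elliptic Banach-Lie algebra $\g$ is a dense ideal of $\psu(R)$ for an infinite dimensional simple real $C^*$-algebra $R$, which is unique up to isomorphism} (Theorem \ref{main}). The ideal is the whole algebra precisely when $\ad\g$ is norm closed, and then we call $\g$ \textit{uniform}. Moreover $R\mapsto\psu(R)$ is a bijection between the isomorphism classes of infinite dimensional simple real $C^*$-algebras and those of infinite dimensional simple uniform elliptic algebras. Thus nothing exceptional appears in infinite dimension, not even an analogue of the spin factors of Jordan theory. We assume neither separability, nor reflexivity, nor a representation on a Hilbert space. The non-uniform algebras stand to the uniform ones as the norm ideals stand to the compact operators; we characterize them among the ideals of $\psu(R)$, but we do not try to list them.

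\smallskip

The material is arranged as follows. Section \ref{s2} recalls the spectral theory of Hermitian operators, and ends by showing that the top of the spectrum of an inner derivation contains a $JB^*$-triple. The passage from ad-nilpotent elements to Jordan structures goes back to Kostrikin and Benkart \cite{benkart}; what we add is the positivity and the norm. In Section \ref{s3} a minimal tripotent in the bidual of this triple becomes an extremal element of a larger Lie algebra. Its orbit generates a Hilbert-Lie algebra, and Schue's theorem then represents $\g$ on a Hilbert space. In Section \ref{s4} we recover the associative product with a Peirce decomposition, in the spirit of the coordinatization of root graded Lie algebras \cite{bm,bz}. Section \ref{s5} contains the converse, which rests on Herstein's Lie theory of rings (compare \cite{robert} for complex $C^*$-algebras), followed by the uniqueness of $R$ and the classification theorem.

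\section{Invariant norms, Jordan triples and the spectrum}\label{s2}

For a Banach space $X$ we write $X'$ for its dual and $\B(X)$ for its bounded operators; $r(T)$ is the spectral radius of $T$. The symbol $[\mathfrak a,\mathfrak b]$ stands for a linear span, and a bar for a norm closure. A Banach-Lie algebra is \textit{simple} if it is not abelian and has no nontrivial closed ideals, and \textit{perfect} if $\g=\overline{[\g,\g]}$. Homomorphisms are assumed to be continuous.

\subsection{Hermitian operators}

\begin{defi}[Hermitian operators]
Let $X$ be a complex Banach space. A \textit{state} is a pair $(v,\varphi)\in X\times X'$ with $\|v\|=\|\varphi\|=\varphi(v)=1$. An operator $T$ is \textit{Hermitian} if $e^{itT}$ is an isometry for all real $t$; equivalently, if the numbers $\varphi(Tv)$ are real for all states. In that case the closure of this set of numbers is the convex hull of $\sigma(T)$, and $\|T\|=r(T)$. Hermitian elements of a unital Banach algebra are defined in the same way and obey the same norm formula \cite{bonsall,sinclair}. Expanding $\re\varphi(e^{itT}v)\le 1$ to second order we obtain
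\begin{equation}\label{square}
\re\varphi(T^2v)\ge 0\qquad\textrm{for every state }(v,\varphi).
\end{equation}
\end{defi}

\begin{defi}[Spectral subspaces]
Let $T$ be Hermitian. For $f\in C_c^\infty(\R)$ write $f(s)=\int\hat f(t)e^{its}dt$ and put $f(T)=\int \hat f(t)e^{itT}dt$. For closed $F\subset\R$, let $X^T(F)$ be the closed subspace of those $v$ with $f(T)v=0$ whenever $\supp f\cap F=\emptyset$.
\end{defi}

\begin{rem}\label{spec}
We will use the following properties of this calculus, see \cite{arveson}.
\begin{enumerate}
\item[(S1)] $X^T(F)=X^T(F\cap\sigma(T))$. This space is zero if $F$ misses $\sigma(T)$, and it is nonzero if the interior of $F$ meets $\sigma(T)$.
\item[(S2)] A bounded bilinear map which is equivariant for the one-parameter groups sends the spectral subspaces of compact sets $F_1,F_2$ into that of $F_1+F_2$.
\item[(S3)] Let $J$ be bounded with $JT_1=T_2J$, so that $Jf(T_1)=f(T_2)J$. If $J$ is injective then $\sigma(T_1)\subset\sigma(T_2)$. The reverse inclusion holds if $J$ has dense range, or if $T_2$ is weak* continuous and $J$ has weak* dense range.
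\item[(S4)] If $J$ as above is onto and $T_1$ vanishes on $\ker J$, then $J$ is a bijection between the spectral subspaces of any closed set $F$ with $0\notin F$. Thus the spectra agree away from $0$.
\end{enumerate}
For the last one, note that $f(T_1)=f(0)$ on $\ker J$. The inverse is obtained by applying $f(T_1)$ to any preimage, with $f=1$ near $F\cap\sigma(T_2)$ and $f=0$ near $0$.
\end{rem}

\subsection{Elliptic Lie algebras}

\begin{defi}[Elliptic and uniform algebras]
A real Banach-Lie algebra $\g$ is \textit{elliptic} if, for some equivalent norm, all the operators $e^{\ad x}$ are isometries. We always use such a norm, and we extend it to $\g_\C$ by $\|w\|=\sup_\theta\|\re(e^{i\theta}w)\|$. Then $i\ad x$ is Hermitian, so $\|\ad x\|=r(\ad x)$. We say that $\g$ is \textit{uniform} if $\|x\|\le C\|\ad x\|$ for some constant $C$. For simple $\g$ this means that $\ad\g$ is closed in $\B(\g)$.
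\end{defi}

\begin{rem}[Abelian ideals are central and the derived algebra is perfect]\label{perfect}
In an elliptic algebra $(\ad a)^2=0$ forces $\ad a=0$, because $1+t\ad a$ is bounded in $t$. Hence abelian ideals are central. Let $\g_1=\overline{[\g,\g]}$ and $\g_2=\overline{[\g_1,\g_1]}$. In the elliptic algebra $\g/\g_2$ the ideal $\g_1/\g_2$ is abelian, hence central. Then $(\ad a)^2=0$ for all $a\in\g/\g_2$, so this quotient is abelian and $\g_1=\g_2$.
\end{rem}

\begin{lema}\label{completion}
Let $\g$ be simple and elliptic, and let $\overline\g$ be the closure of $\ad\g$ in $\B(\g)$. Then $\overline\g$ is simple, elliptic and uniform, and $\ad$ maps $\g$ injectively onto a dense ideal of $\overline\g$.
\end{lema}
\begin{proof}
The elements $D\in\overline\g$ are derivations and $e^D$ is an isometry, so $\overline\g$ is elliptic. Since $[D,\ad x]=\ad(Dx)$, the image of $\g$ is an ideal. A closed ideal containing $D\ne0$ pulls back to a closed ideal of $\g$ containing $D(\g)\neq 0$, so it contains $\ad\g$. Hence $\overline\g$ is simple. The same formula says that the injective map $\ad$ intertwines $D$ with $\ad_{\overline\g}D$, thus $\|D\|=r(D)\le r(\ad_{\overline\g}D)$ by (S3).
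\end{proof}

\begin{defi}
A Banach-Lie algebra is \textit{quasi-simple} if it is nonzero, perfect, and all its proper closed ideals are central.
\end{defi}

\begin{lema}\label{quasi}
Let $\mathfrak c$ be a finite dimensional central subspace of a Banach-Lie algebra $\mathfrak d$, with $\mathfrak d/\mathfrak c$ simple. Then $\s=\overline{[\mathfrak d,\mathfrak d]}$ is quasi-simple and $\s+\mathfrak c=\mathfrak d$.
\end{lema}
\begin{proof}
If $\mathfrak i$ is a noncentral closed ideal of $\mathfrak d$, then $\mathfrak i+\mathfrak c$ is closed, so it equals $\mathfrak d$ and $[\mathfrak i,\mathfrak i]=[\mathfrak d,\mathfrak d]$. This applies to $\s$, and then to any noncentral closed ideal of $\s$, which is an ideal of $\s+\mathfrak c=\mathfrak d$.
\end{proof}

\subsection{A $JB^*$-triple at the top of the spectrum}

\textit{From here to the end of Section \ref{s4}, $\g$ is an infinite dimensional, simple, uniform elliptic algebra.} We identify it with $\ad\g\subset\B(X)$, where $X=\g_\C$, and we give it the operator norm. Then $L=\g\oplus i\g$ is a closed Lie subalgebra of $\B(X)$. The formula $(a+ib)^*=-a+ib$, for $a,b\in\g$, defines a bounded antilinear involution of $L$ with $[x,y]^*=[y^*,x^*]$. If $h=h^*\in L$, then $h$ is Hermitian on $X$ and $\ad h$ is Hermitian on $L$. We put
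$$
\{x,y,z\}=\tfrac12[[x,y^*],z],\qquad (x\sq y)z=\{x,y,z\}.
$$

\begin{defi}[Top subspaces]
Let $0\ne h=h^*\in L$ and $r_h=r(\ad h)>0$. The involution shows that $\sigma(\ad h)$ is symmetric, so it contains $r_h$. For $0<\varepsilon<1$ put
$$
L_h(\varepsilon)=L^{\ad h}\big([(1-\varepsilon)r_h,r_h]\big)\neq 0.
$$
By (S1) and (S2), the subspace $L_h(1/4)$ is abelian, and its elements satisfy $(\ad x)^3=0$ on $L$. If $x\in L_h(1/8)$ then $(\ad x)^2L\subset L_h(1/4)$. Likewise, using $\ad h$ on $\B(X)$, there is an $m$ such that $x^m=0$ for all $x\in L_h(1/4)$.
\end{defi}

\begin{rem}[Kostrikin's identity]
In any complex Lie algebra, $(\ad x)^3=0$ implies
\begin{equation}\label{kos}
\big(\ad((\ad x)^2y)\big)^2=(\ad x)^2(\ad y)^2(\ad x)^2,
\end{equation}
see \cite{benkart}. Indeed, with $P=\ad x$ and $Q=\ad y$, the relation $\ad(P^3y)=0$ gives $P^2QP=PQP^2$ and $P^2QP^2=0$, and one then squares $P^2Q-2PQP+QP^2$.
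\end{rem}

\begin{defi}[$JB^*$-triples \cite{kaup}]
A \textit{$JB^*$-triple} is a complex Banach space with a continuous triple product, symmetric and bilinear in the outer variables and antilinear in the middle one, such that
$$
[a\sq b,x\sq y]=\{a,b,x\}\sq y-x\sq\{b,a,y\},
$$
and such that $y\sq y$ is Hermitian, has nonnegative spectrum and has norm $\|y\|^2$.
\end{defi}

\begin{teo}\label{triple}
Let $0\ne x\in L_h(1/8)$ and $E=\overline{(\ad x)^2L}$. Then $E\ne0$, $[E,E]=0$ and $[E,[E,L]]\subset E$. With an equivalent norm, $E$ is a $JB^*$-triple.
\end{teo}
\begin{proof}
We first show that there is $\delta>0$ with
\begin{equation}\label{cube}
\|\{y,y,y\}\|\ge\delta\|y\|^3\qquad\textrm{for all } y\in L_h(1/4).
\end{equation}
Otherwise take unit vectors $y_n$ in this space with $\{y_n,y_n,y_n\}\to0$. Let $y=a+ib$ and $y^*=a-ib$ be the classes of $(y_n)$ and $(y_n^*)$ in the Banach algebra $\ell^\infty(\B(X))/c_0(\B(X))$, with $a,b$ Hermitian. The Hermitian element $k=[y,y^*]$ commutes with $y$. By the Kleinecke-Shirokov theorem it is quasinilpotent, so $k=0$. Thus $a$ and $b$ commute. They have real spectra and $y^m=0$, so Gelfand theory gives $r(a)=r(b)=0$. Hence $y=0$, which contradicts $\|y\|=1$.

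\smallskip

By (\ref{cube}), $E$ contains $(\ad x)^2x^*=-2\{x,x,x\}\ne0$. It is abelian because $E\subset L_h(1/4)$. Identity (\ref{kos}) gives $[y,[y,L]]\subset E$ for $y\in E$, and polarizing we get $[E,[E,L]]\subset E$. Therefore $E$ is closed under the triple product, which is symmetric in the outer variables. The Jordan triple identity follows from the Jacobi identity and from $[[a,b^*],y^*]=-2\{b,a,y\}^*$.

\smallskip

Let $y\in E$. The operator $y\sq y$ is the restriction of $\frac12\ad[y,y^*]$, so it is Hermitian on $E$, and $e^{it(y\sq y)}$ is an automorphism of the triple product. The operators $T_1=\ad(y+y^*)$ and $T_2=\ad(iy-iy^*)$ are Hermitian on $L$. Since $[y,z]=0$ for $z\in E$, we have
$$
(T_1^2+T_2^2)z=2[y,[y^*,z]]=4\{y,y,z\}.
$$
By (\ref{square}) and the Hahn-Banach theorem, $\varphi(\{y,y,z\})\ge0$ for every state $(z,\varphi)$ of $E$. Hence $y\sq y$ has nonnegative spectrum, and
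$$
|y|:=r(y\sq y)^{1/2}=\|y\sq y\|^{1/2}=\sup_{(z,\varphi)}\varphi(\{y,y,z\})^{1/2}.
$$
Each term on the right is the seminorm of a positive sesquilinear form. So $|\cdot|$ is a seminorm, and it is an equivalent norm by (\ref{cube}). Being defined by a spectral radius, it is preserved by the bounded automorphisms of the triple product. Therefore $y\sq y$ is also Hermitian for $|\cdot|$, and its operator norm for $|\cdot|$ is $r(y\sq y)=|y|^2$.
\end{proof}

\section{The bidual and the standard representation}\label{s3}

Fix $E$ as in Theorem \ref{triple}. The set of adjoints $E^*$ is a $JB^*$-triple as well, since it is obtained from $-h$ and $x^*$. Let $G$ be the group generated by the operators $e^{\ad a}$, $a\in\g$. It consists of isometric $*$-automorphisms of $L$. We extend the action of $G$ and the involution to $L''$ by weak* continuity. For a closed subspace $F\subset L$, we identify $F''$ with the weak* closure of $F$ in $L''$.

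\subsection{Extremal elements in the bidual}

\begin{rem}[Biduals of $JB^*$-triples]\label{bidual}
We need three known results.
\begin{enumerate}
\item The bidual of a $JB^*$-triple $E$ is a $JB^*$-triple, whose product extends that of $E$ and is separately weak* continuous \cite{dineen,bt}.
\item If $E\ne0$, then $E''$ contains a \textit{minimal tripotent}: an element $e\neq0$ with $\{e,e,e\}=e$ and $\{e,E'',e\}=\C e$. One is attached to each extreme point of the unit ball of $E'$ \cite{fr}.
\item If $F_1,\dots,F_m$ are isomorphic to $JB^*$-triples, each bounded multilinear map $F_1\times\dots\times F_m\to L$ has a unique separately weak* continuous multilinear extension $F_1''\times\dots\times F_m''\to L''$. Indeed, by \cite{bv} this holds whenever all bounded operators $F_i\to F_j'$ with $i\ne j$ are weakly compact, and these factor through Hilbert spaces by the Grothendieck inequality for $JB^*$-triples \cite{hkpp}.
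\end{enumerate}
\end{rem}

\begin{defi}[The algebra $\widehat L$]
For $a,b\in L''$ let $[a,b]=\lim_\alpha\lim_\beta[a_\alpha,b_\beta]$ be the first Arens bracket, where $a_\alpha\to a$ and $b_\beta\to b$ are bounded nets in $L$ and the limits are weak*. It is bilinear with $\|[a,b]\|\le2\|a\|\|b\|$, and $G$ acts by automorphisms of it. It is weak* continuous in $a$, and also in $b$ when $a\in L$. Let $\mathcal F$ be the family formed by the lines of $L$ and the spaces $gE$, $gE^*$ for $g\in G$. We let $\widehat L$ be the subalgebra of $L''$ generated by the spaces $F''$, $F\in\mathcal F$.
\end{defi}

\begin{lema}\label{hat}
$\widehat L$ is a Lie algebra containing $L$. It is invariant under $G$ and under the involution, and $[a,b]^*=[b^*,a^*]$ on $\widehat L$. Moreover $[E'',E'']=0$, $[E'',[E'',\widehat L]]\subset E''$, and the triple product of $E''$ is $\frac12[[a,b^*],c]$.
\end{lema}
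\begin{proof}
Let $P$ be a bracket monomial in which each of $m$ variables occurs once, numbered from left to right, and let $s_j\in F_j''$ with $F_j\in\mathcal F$. By induction on $m$, the two continuity properties of the Arens bracket give
$$
P(s_1,\dots,s_m)=\lim_{\alpha_1}\cdots\lim_{\alpha_m}P(s_{1,\alpha_1},\dots,s_{m,\alpha_m})
$$
for bounded nets $s_{j,\alpha_j}\to s_j$ in $F_j$. So $P$ agrees on $F_1''\times\dots\times F_m''$ with the extension of Remark \ref{bidual}(3), and it is separately weak* continuous there. The values of such monomials span $\widehat L$. Each of the assertions, antisymmetry and the Jacobi identity included, is a relation between monomials that holds when $s_j\in F_j$. Hence it holds when $s_j\in F_j''$.
\end{proof}

\begin{defi}[Extremal elements]
A nonzero element $u$ of a complex Lie algebra is \textit{extremal} if $[u,[u,a]]=f_u(a)u$ for all $a$, with $f_u$ a linear functional.
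\end{defi}

\begin{prop}\label{extremal}
A minimal tripotent $e\in E''$ is extremal in $\widehat L$, and $f_e(e^*)=-2$.
\end{prop}
\begin{proof}
By Lemma \ref{hat} we have $(\ad e)^3=0$ on $\widehat L$, and $(\ad e)^2b^*=-2\{e,b,e\}$ for $b\in E''$. In particular $(\ad e)^2e^*=-2e$, and (\ref{kos}) gives $4(\ad e)^2=(\ad e)^2(\ad e^*)^2(\ad e)^2$. Now $(\ad e^*)^2a=((\ad e)^2a^*)^*$ belongs to $(E'')^*$ for each $a\in\widehat L$. Therefore $(\ad e)^2\widehat L\subset\{e,E'',e\}=\C e$.
\end{proof}

\subsection{The Hilbert-Lie algebra of an extremal orbit}

Fix $e$ as above, and let $K\subset\widehat L$ be the Lie subalgebra generated by $Ge\cup Ge^*$. It is invariant under $G$ and under the involution.

\begin{rem}[Algebras generated by extremal elements]\label{csuw}
The following is proved by Cohen, Steinbach, Ushirobira and Wales \cite[Theorems 2.6 and 4.1, Proposition 3.3]{csuw}, building on work of Zelmanov and Kostrikin. A complex Lie algebra generated by extremal elements has a unique symmetric bilinear form $f$ with $f(u,\cdot)=f_u$ for all extremal $u$, and this form is invariant. If the generators are finite in number, the algebra is finite dimensional. In a finite dimensional simple algebra, the extremal elements are the long root vectors.

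\smallskip

If $u,v\in K$ are extremal in $\widehat L$, so is $e^{\ad u}v=v+[u,v]+\frac12f_u(v)u$. Hence, as in \cite[Lemma 2.5]{csuw}, each $b\in K$ is a sum of elements $u_j\in K$ that are extremal in $\widehat L$. We fix such a sum and put $f_b=\sum_jf_{u_j}$. This functional extends $f(b,\cdot)$ from $K$ to $\widehat L$, and it is bounded for the norm of $L''$.
\end{rem}

\begin{defi}
A \textit{Hilbert-Lie algebra} is a real Banach-Lie algebra whose norm comes from an inner product for which every $\ad a$ is skew-symmetric.
\end{defi}

\begin{prop}\label{hilbert}
The formula $\langle a,b\rangle=-\frac12f(a,b^*)$ defines an inner product on $K$. The completion $\kk$ of $\{a\in K:a^*=-a\}$ is a nonabelian Hilbert-Lie algebra.
\end{prop}
\begin{proof}
By uniqueness, $f$ is $G$-invariant and $f(a^*,b^*)=\overline{f(a,b)}$. So the form is Hermitian, it satisfies $\langle[c,a],b\rangle=\langle a,[c^*,b]\rangle$, and $\langle u,u\rangle=1$ for $u\in Ge$. A finite subset of $K$ lies in a subalgebra $K_0$ generated by some $u_1,\dots,u_n\in Ge$ and their adjoints. This subalgebra is finite dimensional, and it is perfect because $u_j=\{u_j,u_j,u_j\}$. Let $\kk_0$ be its skew-adjoint part.

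\smallskip

An element $a\in\kk_0$ is the weak* limit of a bounded net $a_\alpha\in\g$. The groups $e^{t\ad a_\alpha}$ are isometric on $L''$, so $\|b+t[a_\alpha,b]\|\le(1+Ct^2)\|b\|$ for $|t|\le1$, with $C$ independent of $\alpha$ and $b$. The same inequality holds for $a$ by weak* lower semicontinuity of the norm. Hence $e^{t\ad a}=\lim_n(1+\frac tn\ad a)^n$ is an isometry of $K_0$. Thus $\kk_0$ is a compact Lie algebra, and being perfect it is semisimple.

\smallskip

The simple ideals of $K_0$ are mutually orthogonal, and on each of them $f$ is a multiple of the Killing form. The components of $u_j$ in these ideals belong to $(\ad u_j)^2K_0=\C u_j$, so $u_j$ lies in a single ideal. Each simple ideal then contains some $u=u_j$, and $\langle u,u\rangle=1$ shows that the form is positive definite on it. Moreover $u$ is a long root vector, so $k=[u,u^*]$ is conjugate to the coroot of a long root, and $\langle k,k\rangle=\langle u^*,[u^*,k]\rangle=2$. Hence all the roots of $K_0$ have length at most $\sqrt2$. It follows that $\|[a,b]\|_2\le\sqrt2\,\|a\|_2\|b\|_2$ for $a,b\in\kk_0$, where $\|\cdot\|_2$ is the norm of the inner product. The constant does not depend on $K_0$, so the bracket extends to the completion.
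\end{proof}

\begin{prop}\label{action}
There is a homomorphism $\rho$ from $\g$ to the bounded skew-symmetric derivations of $\kk$ with the following property. For each $c\in K\cap\kk$, the operator $\ad c$ is the limit of a bounded net of $\rho(\g)$ in the weak operator topology.
\end{prop}
\begin{proof}
Each $g\in G$ induces an isometric automorphism $U_g$ of $\kk$, and a unitary operator on $\kk_\C$. For $x\in\g$ and $a,b\in K$,
$$
\langle U_{e^{t\ad x}}a,b\rangle=-\frac12\sum_{n\ge0}\frac{t^n}{n!}f_{b^*}((\ad x)^na).
$$
So this unitary group is strongly continuous, and the $n$-th moment of the spectral measure of $a$ is $O(\|\ad x\|^n)$. That measure is then supported in $[-\|\ad x\|,\|\ad x\|]$. As $K$ is dense, the generator $\rho(x)$ of the group is a bounded derivation, with $\|\rho(x)\|\le\|\ad x\|$ and
$$
\langle\rho(x)a,b\rangle=-\tfrac12f_{b^*}([x,a]).
$$
Thus $\rho$ is linear and bounded. Differentiating $\rho(gx)=U_g\rho(x)U_g^{-1}$ along $g=e^{t\ad y}$ shows that it is a homomorphism.

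\smallskip

Let $x_\alpha\in\g$ be a bounded net converging weak* to $c$, and let $u$ be extremal in $\widehat L$. By antisymmetry in $\widehat L$, and continuity of the Arens bracket in its left variable,
$$
f_u([x_\alpha,a])u=[[[x_\alpha,a],u],u]\longrightarrow[[[c,a],u],u]=f_u([c,a])u.
$$
Hence $\langle\rho(x_\alpha)a,b\rangle\to\langle[c,a],b\rangle$ for all $a,b\in K$.
\end{proof}

\subsection{Standard realizations}

In what follows $\h$ is an infinite dimensional Hilbert space over $\F=\R,\C$ or $\HH$. We write $\uu(\h)$ for its bounded skew-adjoint operators, $\uu_2(\h)$ for the Hilbert-Schmidt ones, and $\z$ for the center of $\uu(\h)$. Thus $\z=i\R1$ if $\F=\C$, and $\z=0$ otherwise.

\begin{rem}[Hilbert-Lie algebras]\label{schue}
We collect three facts.
\begin{enumerate}
\item A Hilbert-Lie algebra is the orthogonal sum of its center and of simple ideals. Each infinite dimensional simple one is isomorphic to some $\uu_2(\h)$, and these are simple. This is Schue's theorem, in the form stated in \cite[Section 1.1]{neebloop}.
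\item Each bounded derivation $D$ of $\uu_2(\h)$ is $\ad T$ for some $T\in\uu(\h)$ \cite[Chapter II]{harpe}. By the open mapping theorem, $\|D\|$ is then equivalent to $\dist(T,\z)$.
\item If a subspace $\mathfrak a\subset\uu(\h)$ is weak* dense, so is $[\mathfrak a,\mathfrak a]$. Indeed, its weak* closure contains $[\uu_2(\h),\uu_2(\h)]$ by separate continuity.
\end{enumerate}
Let us recall the argument for (2), which needs no separability. For a subspace $F\subset\h$ with $3\le\dim F<\infty$, averaging over a compact group gives $T_F\in\uu(\h)$ with $D=\ad T_F$ on $[\uu(F),\uu(F)]$. If $F\subset F_1$, then $T_{F_1}-T_F$ acts on $F$ as an element of $\z$. After normalizing on one fixed subspace, the restrictions $T_F|_F$ define a skew-symmetric operator $T$ on all of $\h$, which is bounded by the closed graph theorem.
\end{rem}

\begin{defi}[Standard realization]
A \textit{standard realization} of $\g$ is a closed, quasi-simple and weak* dense subalgebra $\s\subset\uu(\h)$, together with a surjective homomorphism $q:\s\to\g$ whose kernel is $\s\cap\z$.
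\end{defi}

\begin{teo}\label{standard}
The algebra $\g$ has a standard realization.
\end{teo}
\begin{proof}
Let $\kk_1$ be a simple ideal of $\kk$. It is perfect, so it is invariant under bounded derivations, and $\rho$ restricts to a representation $\rho_1$ on $\kk_1$. By Proposition \ref{action}, for $c$ in a dense subset of $\kk_1$ the operator $\ad c$ is a weak limit of a bounded net of $\rho_1(\g)$. In particular $\rho_1\ne0$, so $\rho_1$ is injective and $\kk_1$ is infinite dimensional. The map $\rho_1$ intertwines $\ad x$ with $\ad\rho_1(x)$, and (S3) gives $\|\ad x\|\le2\|\rho_1(x)\|$. Since $\g$ is uniform, $\rho_1$ is an isomorphism onto a closed algebra.

\smallskip

Identify $\kk_1$ with $\uu_2(\h)$ and let $\mathfrak d=\{T\in\uu(\h):\ad T\in\rho_1(\g)\}$. This is a closed subalgebra with $\mathfrak d/\z\cong\g$. For $c$ as above there is a bounded net $T_\alpha\in\mathfrak d$ with $\ad T_\alpha\to\ad c$ weakly. A weak* cluster point $T$ of this net has $\ad T=\ad c$, so $c\in T+\z$. Hence $\mathfrak d$ is weak* dense in $\uu(\h)$. By Lemma \ref{quasi} and Remark \ref{schue}(3), $\s=\overline{[\mathfrak d,\mathfrak d]}$ is a standard realization.
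\end{proof}

\section{The associative envelope and its Lie algebra}\label{s4}

\begin{defi}[Real $C^*$-algebras]
A \textit{real $C^*$-algebra} $B$ is a closed $*$-algebra of operators on a real Hilbert space; our reference is \cite{li}. It is \textit{simple} if it has no nontrivial closed ideals. Its complexification $A=B\otimes\C$ is a $C^*$-algebra with the complex linear antiautomorphism $(a+ib)^t=a^*+ib^*$, $a,b\in B$. The complexification of $\uu(B)$ is $A^-=\{a\in A:a^t=-a\}$. We put $\{a\}=a-a^t$. For $k\in A^-$,
\begin{equation}\label{brace}
[\{a\},k]=\{ak-ka\}.
\end{equation}
\end{defi}

\begin{rem}[The complex picture]\label{picture}
Let $\h_0$ be the complexification of $\h$ if $\F=\R$, and the underlying complex space otherwise. The complexification $\fW$ of $\uu(\h)$ acts faithfully on $\h_0$. If $\F=\C$ it is $\B(\h_0)$. If $\F=\R$ (resp. $\HH$), it consists of the operators that are skew for a symmetric (resp. alternating) form $(v,w)=\langle v,Jw\rangle$, with $J$ antiunitary. In all cases:
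\begin{enumerate}
\item[(W1)] If $0\ne w\in\h_0$, then $\fW w$ has codimension at most one, and $T\fW w\ne0$ for each nonzero $T\in\fW$.
\item[(W2)] If $T_1,\dots,T_m\in\fW$, then $T_1\cdots T_m-(-1)^mT_m\cdots T_1\in\fW$.
\end{enumerate}
For (W1), note that $\fW w=\h_0$ unless $\F=\R$, and in that case $T$ has rank at least two. If $B\subset\B(\h)$, then $A$ acts on $\h_0$, and an element $a$ is zero as soon as $a$ and $a^t$ both act as zero. In particular, for $x\in A^-$ the relation $x^2=0$ can be tested on $\h_0$. By the \textit{singular values} of an operator $T$ we mean the nonzero points of the spectrum of $|T|$, counted without multiplicity.
\end{rem}

\subsection{Square-zero elements}

Let $(\s,q)$ be a standard realization of $\g$, and let $\fS=\s_\C\subset\fW$. Given $0\neq h=h^*\in L$, choose a self-adjoint lift $\tilde h\in\fS$. By (S4), each $x\in L_h(1/4)$ has a unique lift $\tilde x$ in the spectral subspace of $\ad\tilde h$ for $[\frac34r_h,r_h]$. By (S4) and (S3), the spectrum of $\ad\tilde h$ on $\fW$ lies in $[-r_h,r_h]$.

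\begin{lema}\label{ranktwo}
If $x\in L_h(1/4)$, then $\tilde x^2=0$ or $\tilde x$ has rank at most two on $\h_0$.
\end{lema}
\begin{proof}
Put $T=\tilde x$ and let $y\in\fW$. The operators $T^2yT^2$ and $T^2yT-TyT^2$ belong to $\fW$ by (W2). By (S2) they lie in the spectral subspace of $[\frac54r_h,\infty)$, so both vanish. Suppose that $w=T^2v\ne0$. Then $T^2\fW w=0$, so $T^2$ has rank one by (W1). Also $T\fW w\subset\ran T^2$, so $T$ has rank at most two.
\end{proof}

\begin{lema}\label{many}
For each $n$ there are $h$ and $x\in L_h(1/4)$ such that $\tilde x^2=0$ and $\tilde x$ has at least $n$ singular values.
\end{lema}
\begin{proof}
Take any $h$ and any nonzero $x_0\in L_h(1/8)$, and put $T=\tilde x_0$.

\smallskip

Assume first that $T$ has infinite rank, so that $T^2=0$. For $y\in\fS$, the operator $TyT=-\frac12(\ad T)^2y$ has square zero and is the lift of an element of $L_h(1/4)$. The space $T\fW T$ contains an operator $Z$ with singular values $1,\dots,n$. If $\F=\C$ take $Z=\sum_kk\langle\cdot,\eta_k\rangle\xi_k$, with orthonormal systems $\xi_k\in\ran T$ and $\eta_k\in\ran T^*$. Otherwise take
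$$
Z=\sum_{k=1}^nk\big((\cdot,\eta_k)\xi_k\mp(\cdot,\xi_k)\eta_k\big),
$$
with $\xi_1,\eta_1,\dots,\xi_n,\eta_n$ orthonormal in $\ran T$, and the upper sign for $\F=\R$. Since $\s$ is convex and weak* dense, it is strongly dense in $\uu(\h)$. So there is a net $Z_\alpha\in T\fS T$ with $Z_\alpha+Z_\alpha^*\to Z+Z^*$ strongly. For a square-zero operator, the positive spectrum of $Z+Z^*$ is its set of singular values. Testing on eigenvectors of $Z+Z^*$, we see that eventually $Z_\alpha$ has a singular value near each of $1,\dots,n$.

\smallskip

Assume now that $T$ has finite rank. The compact operators in $\s$ form a noncentral closed ideal, so all the elements of $\s$ are compact. By weak* density and the Hahn-Banach theorem, $\s$ consists of all the compact elements of $\uu(\h)$. Choose a finite rank $Z\in\fW$ with $Z^2=0$ and $n$ singular values, for instance an orthogonal sum of multiples of one square-zero operator. Its polar part $V$ belongs to $\fS$. For $\tilde h=[V,V^*]$ we have $\sigma(\ad\tilde h)\subset[-2,2]$ and $[\tilde h,Z]=2Z$. Hence $x=q(Z)$ and $h=q(\tilde h)$ will do.
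\end{proof}

\subsection{The Peirce decomposition}

The next theorem is stated in enough generality to give both the existence and the uniqueness of the envelope.

\begin{teo}\label{envelope}
Let the real $C^*$-algebra $B$ be generated by a closed quasi-simple subalgebra $\s\subset\uu(B)$. Let $\pi:B\to\B(\h)$ be a $*$-homomorphism with $\pi(\s)$ weak* dense in $\uu(\h)$. Suppose that some $x\in\s_\C$ has $x^2=0$, and that $\pi(x)$ has at least three singular values on $\h_0$. Then $\s=\su(B)$.
\end{teo}
\begin{proof}
Put $\fS=\s_\C\subset A^-$. A noncentral closed $*$-invariant ideal of $\fS$ equals $\fS$. We will find a noncentral $u\in\fS$ with $[u,A^-]\subset\fS$.

\smallskip

\textit{Step 1: three orthogonal elements.} If $z\in\fS$ has square zero, then $[[z(z^*z)^k,z^*],z]=2z(z^*z)^{k+1}$. Hence $z\,g(z^*z)\in\fS$ for every continuous function $g$. Choose $g_1,g_2,g_3$ with disjoint supports so that the elements $x_i=x\,g_i(x^*x)\in\fS$ have $\pi(x_i)\ne0$. Then $x_ix_j=0$ for all $i,j$, and $x_i^*x_j=x_ix_j^*=0$ for $i\ne j$. Applying (W1) and the density of $\pi(\s)$ twice, we find $y,y'\in\fS$ such that
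$$
c=x_1yx_2y'x_3^*\ne0.
$$

\textit{Step 2: the Peirce spaces.} Let $M=A''$, and let $\fM$ be the weak* closure of $\fS$ in $M$. It is a $*$-invariant Lie algebra on which $t=-1$, and $\fM\cap A=\fS$ by the Hahn-Banach theorem. It contains the polar parts $v_i=\lim_nx_i(x_i^*x_i+1/n)^{-1/2}$. The six projections $p_i=v_iv_i^*$ and $p_{-i}=v_i^*v_i$ are mutually orthogonal; let $p_0$ be the complement of their sum. For $i,j\in\{0,\pm1,\pm2,\pm3\}$ put $M_{ij}=p_iMp_j$. Since $p_i^t=p_{-i}$, we have $M_{ij}^t=M_{-j,-i}$.

The elements $p_i-p_{-i}=[v_i,v_i^*]$, $i=1,2,3$, belong to $\fM$. They act on $M_{ij}$ with weight $\epsilon_i-\epsilon_j$, where $\epsilon_{-i}=-\epsilon_i$ and $\epsilon_0=0$, so $\fM$ is the sum of its weight spaces. For $i\ne j$, this weight occurs only in $M_{ij}$ and $M_{-j,-i}$. Therefore, if we put
$$
N_{ij}=p_i\fM p_j\qquad(i\ne j),
$$
then $\{N_{ij}\}\subset\fM$ is the weight space of $\epsilon_i-\epsilon_j$, and $N_{ij}^t=N_{-j,-i}$. We claim that
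\begin{equation}\label{rule}
N_{ij}N_{jk}\subset N_{ik}\qquad\textrm{if }|i|\ne|k|.
\end{equation}
Let $a\in N_{ij}$ and $b\in N_{jk}$. Take $\alpha,\beta\in\fM$ of weights $\epsilon_i-\epsilon_j$ and $\epsilon_j-\epsilon_k$, with $p_i\alpha=a$ and $\beta p_k=b$. Since $i\ne j$ and $i\neq-k$, we have $p_i\beta=0$. Hence $ab=p_i[\alpha,\beta]p_k\in N_{ik}$.

\smallskip

\textit{Step 3: products along paths.} A \textit{path} is a sequence $(i_0,\dots,i_m)$ of indices, $m\ge1$, in which consecutive terms are different. A \textit{product along it} is an element $a_1\cdots a_m$ with $a_s\in N_{i_{s-1}i_s}$. We claim that
\begin{quote}
$(\ast)$ if $|i_0|\ne|i_m|$ and the $|i_s|$ take at least three values, then every product along the path lies in $N_{i_0i_m}$.
\end{quote}
By (\ref{rule}) we may delete an interior term $i_s$ whenever $|i_{s-1}|\ne|i_{s+1}|$. Such an $s$ exists, for otherwise there would be at most two values. If $m=2$ we are done. If $m\ge3$, the deletion preserves the hypothesis, unless there are exactly three values and $|i_s|$ occurs only once. In that case the other two values are $|i_0|$ and $|i_m|$, and we delete instead an interior neighbour of $i_s$. This is allowed because $|i_s|$ occurs only once, and it removes no value. The claim follows by induction on $m$.

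Let $W$ be the span of all products along paths. It is a $t$-invariant subalgebra of $M$. If $\fM_1$ is the sum of the spaces of nonzero weight, then $\fM_1+[\fM_1,\fM_1]$ is a $*$-invariant ideal of $\fM$, and it is contained in $W$. Its weak* closure meets $\fS$ in a closed ideal containing the noncentral element $x_1$, so it contains $\fS$. Since $\fS$ generates $A$, the algebra $W$ is weak* dense in $M$.

\smallskip

\textit{Step 4: the element $u$.} We have $x_i\in N_{i,-i}$ and $x_3^*\in N_{-3,3}$. By (\ref{rule}), $c=c_1c_2\in N_{13}$, where
$$
c_1=x_1yp_2\in N_{12},\qquad c_2=x_2y'x_3^*\in N_{23}.
$$
Thus $u=\{c\}$ belongs to $\fM\cap A=\fS$. It is not central, being a nonzero vector of nonzero weight. Let $w$ be a product along a path from $j$ to $l$. We show that $\{cw-wc\}\in\fM$. Note that $cw=0$ unless $j=3$, and $wc=0$ unless $l=1$.

If $j=3$ and $l=1$, then $c_2w\in N_{21}$ and $wc_1\in N_{32}$ by $(\ast)$. These elements, $c_1$ and $c_2$ involve only positive indices, and their transposes only negative ones. From $cw-wc=[c_1,c_2w]+[c_2,wc_1]$ we therefore get
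$$
\{cw-wc\}=[\{c_1\},\{c_2w\}]+[\{c_2\},\{wc_1\}]\in\fM.
$$
If $j=3$ and $l\ne\pm1$, then $cw\in N_{1l}$ by $(\ast)$. If $j=3$ and $l=-1$, then $c_2w\in N_{2,-1}$ by $(\ast)$, and (\ref{brace}) gives $\{cw\}=[\{c_1\},\{c_2w\}]\in\fM$. If $l=1$ and $j\ne\pm3$, then $wc\in N_{j3}$. Finally if $l=1$ and $j=-3$, then $wc_1\in N_{-3,2}$ and $\{wc\}=-[\{c_2\},\{wc_1\}]\in\fM$.

By density, $\{cw-wc\}\in\fM$ for all $w\in M$. With (\ref{brace}) this gives $[u,A^-]\subset\fM\cap A=\fS$.

\smallskip

\textit{Step 5: conclusion.} By the Jacobi identity, $\{z\in\fS:[z,A^-]\subset\fS\}$ is a closed $*$-invariant ideal of $\fS$. It contains $u$, so $[\fS,A^-]\subset\fS$. Now let
$$
Y=\{a\in A:\{[a,b]\}\in\fS\textrm{ for all }b\in A\}.
$$
This set contains $\fS$ by (\ref{brace}). It is a closed subalgebra, because $[aa',b]=[a,a'b]+[a',ba]$. Hence $Y=A$, and $[A^-,A^-]\subset\fS$. So $\su(B)\subset\s$, and the other inclusion holds because $\s$ is perfect.
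\end{proof}

\begin{coro}\label{existence}
$\g\cong\psu(B)$ for an infinite dimensional simple real $C^*$-algebra $B$.
\end{coro}
\begin{proof}
Let $\s$ be a standard realization and let $B\subset\B(\h)$ be the real $C^*$-algebra that it generates. By Lemma \ref{many} and Theorem \ref{envelope}, $\s=\su(B)$. By density the center of $\s$ is $\s\cap\z$, so $\g\cong\psu(B)$. The algebra $B$ is weak* dense in $\B(\h)$, and then so is any nonzero closed ideal $I$ of $B$. By Remark \ref{schue}(3), $\su(I)$ is weak* dense in $\uu(\h)$. Therefore the closed ideal $\s\cap I\supset\su(I)$ of $\s$ is not central. Hence $\s\subset I$ and $I=B$.
\end{proof}

\section{The Lie algebra of a simple real $C^*$-algebra}\label{s5}

Let $R$ be an infinite dimensional simple real $C^*$-algebra. An irreducible representation of $R$ is faithful, and its commutant is $\R$, $\C$ or $\HH$. So we may regard $R$ as a weak* dense subalgebra of some $\B(\h)$, with $\h$ infinite dimensional. In particular $R$ is a prime ring and satisfies no polynomial identity.

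\subsection{Simplicity and isomorphisms}

\begin{rem}[Herstein's theory]\label{herstein}
Consider a prime ring with involution, of characteristic zero and without polynomial identities. Let $S$ be its set of skew elements, and let $U$ be a noncentral Lie ideal of $S$. Then $U\supset[J\cap S,S]$ for some nonzero $*$-ideal $J$ of the ring, and the subring generated by $U$ contains a nonzero ideal. See Erickson \cite{erickson} and Lanski \cite{lanski}.
\end{rem}

\begin{teo}\label{converse}
The algebra $\psu(R)$ is infinite dimensional, simple, elliptic and uniform. The algebra $\su(R)\subset\uu(\h)$ is a standard realization of it, and it generates $R$.
\end{teo}
\begin{proof}
Put $\s=\su(R)$. It is elliptic, and it is weak* dense in $\uu(\h)$ by Remark \ref{schue}(3). So its center is $\s\cap\z$, and $\psu(R)$ is elliptic and infinite dimensional. Let $\mathfrak i$ be a noncentral closed ideal of $\s$. By Remark \ref{perfect}, $\mathfrak i_1=\overline{[\mathfrak i,\mathfrak i]}$ is a nonzero perfect ideal of $\s$. Hence
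$$
[\mathfrak i_1,\uu(R)]\subset\overline{[\mathfrak i_1,[\mathfrak i_1,\uu(R)]]}\subset\overline{[\mathfrak i_1,\s]}\subset\mathfrak i_1,
$$
and $\mathfrak i_1$ is a noncentral Lie ideal of $\uu(R)$. All the nonzero ideals of $R$ are dense, so Remark \ref{herstein} shows that $\mathfrak i_1=\s$ and that $\s$ generates $R$. Thus $\s$ is quasi-simple and $\psu(R)$ is simple.

\smallskip

Let $T\in\s$ have class $\dot T\in\psu(R)$. By (S3) and (S4),
$$
\|\ad T|_{\uu_2(\h)}\|\le r(\ad T|_{\uu(\h)})\le r(\ad T|_\s)=\|\ad\dot T\|.
$$
The left side is equivalent to $\dist(T,\z)$. This is in turn equivalent to $\|\dot T\|$, because $\s+\z$ is closed. So $\psu(R)$ is uniform.
\end{proof}

\begin{teo}\label{unique}
Let $R_1,R_2$ be infinite dimensional simple real $C^*$-algebras. Every isomorphism $\psu(R_1)\to\psu(R_2)$ is induced by a unique $*$-isomorphism $R_1\to R_2$.
\end{teo}
\begin{proof}
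Use the isomorphism to identify both Lie algebras with $\g$. Then $\s_j=\su(R_j)$, with the quotient maps $q_j$, are two standard realizations of $\g$. Put
$$
\mathfrak d=\{(a_1,a_2)\in\s_1\oplus\s_2:q_1a_1=q_2a_2\},\qquad\mathfrak c=\ker q_1\oplus\ker q_2.
$$
By Lemma \ref{quasi}, $\s=\overline{[\mathfrak d,\mathfrak d]}$ is quasi-simple and $\s+\mathfrak c=\mathfrak d$. Its projection to $R_j$ contains $[\s_j,\s_j]$. Hence the real $C^*$-algebra $B\subset R_1\oplus R_2$ generated by $\s$ projects onto each $R_j$.

\smallskip

By Lemma \ref{many} there are $h$ and $x\in L_h(1/4)$ whose lift $\tilde x_1$ to the first realization has square zero and at least $17$ singular values. The operators $\tilde x_1(\tilde x_1^*\tilde x_1)^k$ span a space of square-zero operators of dimension at least $17$. So the Lie algebra generated by $x$ and $x^*$ has dimension at least $17$. If the second lift $\tilde x_2$ had rank at most two, this Lie algebra would be a quotient of an algebra of operators on $\ran\tilde x_2+\ran\tilde x_2^*$, and it would have dimension at most $16$. Thus $\tilde x_2^2=0$ by Lemma \ref{ranktwo}.

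The element $\tilde x=(\tilde x_1,\tilde x_2)\in\mathfrak d_\C$ lies in a spectral subspace on which $\ad(\tilde h_1,\tilde h_2)$ is invertible, so $\tilde x\in\s_\C$. We apply Theorem \ref{envelope}, with $\pi$ the first projection, and obtain $\s=\su(B)$.

\smallskip

The kernel of the projection $B\to R_1$ is $0\oplus I$, with $I$ a closed ideal of $R_2$. If $I=R_2$, then $0\oplus\s_2\subset\s\subset\mathfrak d$, which is absurd. So this projection is injective, and likewise the other one. Therefore $B$ is the graph of a $*$-isomorphism, which induces the given map because $\s+\mathfrak c=\mathfrak d$. Two $*$-isomorphisms inducing the same map differ on $\s_1$ by central elements. Hence they agree on $\overline{[\s_1,\s_1]}=\s_1$, and then on $R_1$.
\end{proof}

\subsection{The classification}

\begin{teo}\label{main}
Let $\g$ be an infinite dimensional simple elliptic Banach-Lie algebra. Then
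\begin{enumerate}
\item There are an infinite dimensional simple real $C^*$-algebra $R$ and an injective homomorphism of $\g$ onto a dense ideal of $\psu(R)$. It is onto $\psu(R)$ if and only if $\g$ is uniform.
\item If $R_1$ is another such $C^*$-algebra and $\g$ has an injective homomorphism with dense range into $\psu(R_1)$, then $R_1\cong R$.
\end{enumerate}
Conversely, let $R$ be any infinite dimensional simple real $C^*$-algebra. An elliptic Banach-Lie algebra that is continuously embedded as a nonzero ideal of $\psu(R)$ is simple if and only if it is perfect.
\end{teo}
\begin{proof}
The first assertion follows from Lemma \ref{completion} and from Corollary \ref{existence} applied to $\overline\g$. For the second one, let $\iota$ be the embedding. By (S3), $r(\ad x)=r(\ad\iota x)$ for $x\in\g$. Since $\psu(R_1)$ is uniform, $\|\iota x\|$ is equivalent to $\|\ad x\|$. Hence $\psu(R_1)\cong\overline\g\cong\psu(R)$, and Theorem \ref{unique} applies.

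\smallskip

For the converse, a simple algebra is clearly perfect. Let $\mathfrak a$ be a perfect algebra embedded as stated, and let $\mathfrak i\neq0$ be a closed ideal of $\mathfrak a$. Since $\psu(R)$ is simple, $\mathfrak a$ is dense in it, and then so is $\mathfrak i$. For $a\in\mathfrak a$, the map $\ad a:\psu(R)\to\mathfrak a$ is bounded by the closed graph theorem. It sends $\mathfrak i$ into $\mathfrak i$, so all its range lies in $\mathfrak i$. Hence $[\mathfrak a,\mathfrak a]\subset\mathfrak i$ and $\mathfrak i=\mathfrak a$.
\end{proof}

\begin{coro}
The map $R\mapsto\psu(R)$ is a bijection from the isomorphism classes of infinite dimensional simple real $C^*$-algebras onto those of infinite dimensional simple uniform elliptic Banach-Lie algebras. The automorphism group of $\psu(R)$ is the group of $*$-automorphisms of $R$.
\end{coro}

\begin{rem}[Examples]
If $R$ is the algebra of compact operators of $\h$, then $\psu(R)=\uu(R)$, and Schue's algebra $\uu_2(\h)$ is one of its dense ideals. Any other infinite dimensional simple $C^*$-algebra, such as a $\mathrm{II}_1$ factor, a Cuntz algebra or the Calkin algebra, gives a simple elliptic algebra that contains no Hilbert-Lie algebra as a dense subalgebra which is itself simple. Two simple complex $C^*$-algebras of infinite dimension give the same Lie algebra exactly when they are isomorphic or anti-isomorphic, since a real $*$-isomorphism between them is either linear or antilinear.
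\end{rem}

\begin{coro}
Let $\mathcal G$ be a connected Banach-Lie group with a bi-invariant Finsler metric, whose Lie algebra is simple and infinite dimensional. Then $\mathcal G/Z(\mathcal G)$ acts faithfully, by inner automorphisms, on a simple real $C^*$-algebra.
\end{coro}
\begin{proof}
The Lie algebra $\g$ is elliptic, and each $\Ad_g$ extends to an automorphism of $\overline\g\cong\psu(R)$. By Theorem \ref{unique} this defines an action of $\mathcal G$ on $R$, with kernel $\ker\Ad=Z(\mathcal G)$. If $T\in\su(R)$ lifts $x\in\g$, then $\exp x$ acts as conjugation by the unitary $e^T$ of the unitization of $R$. These exponentials generate $\mathcal G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arveson} W. Arveson, \textit{On groups of automorphisms of operator algebras}, J. Funct. Anal. 15 (1974), 217--243.

\bibitem{bbz} Yu. Bahturin, A. Baranov, A. Zalesski, \textit{Simple Lie subalgebras of locally finite associative algebras}, J. Algebra 281 (2004), 225--246.

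\bibitem{baranov} A. Baranov, \textit{Finitary simple Lie algebras}, J. Algebra 219 (1999), 299--329.

\bibitem{bt} T. Barton, R. Timoney, \textit{Weak*-continuity of Jordan triple products and its applications}, Math. Scand. 59 (1986), 177--191.

\bibitem{beltita} D. Belti\c{t}\u{a}, \textit{Smooth homogeneous structures in operator theory}, Chapman \& Hall/CRC, 2006.

\bibitem{benkart} G. Benkart, \textit{On inner ideals and ad-nilpotent elements of Lie algebras}, Trans. Amer. Math. Soc. 232 (1977), 61--81.

\bibitem{bz} G. Benkart, E. Zelmanov, \textit{Lie algebras graded by finite root systems and intersection matrix algebras}, Invent. Math. 126 (1996), 1--45.

\bibitem{bm} S. Berman, R. Moody, \textit{Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy}, Invent. Math. 108 (1992), 323--347.

\bibitem{bv} F. Bombal, I. Villanueva, \textit{Multilinear operators on spaces of continuous functions}, Funct. Approx. Comment. Math. 26 (1998), 117--126.

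\bibitem{bonsall} F. Bonsall, J. Duncan, \textit{Numerical ranges of operators on normed spaces and of elements of normed algebras}, Cambridge University Press, 1971.

\bibitem{csuw} A. Cohen, A. Steinbach, R. Ushirobira, D. Wales, \textit{Lie algebras generated by extremal elements}, J. Algebra 236 (2001), 122--154. Numbering as in arXiv:math/9903077.

\bibitem{cgm} J. Cuenca, A. Garc\'{\i}a, C. Mart\'{\i}n, \textit{Structure theory for $L^*$-algebras}, Math. Proc. Cambridge Philos. Soc. 107 (1990), 361--365.

\bibitem{dineen} S. Dineen, \textit{Complete holomorphic vector fields on the second dual of a Banach space}, Math. Scand. 59 (1986), 131--142.

\bibitem{dfgg} C. Draper, A. Fern\'andez L\'opez, E. Garc\'{\i}a, M. G\'omez Lozano, \textit{The socle of a nondegenerate Lie algebra}, J. Algebra 319 (2008), 2372--2394.

\bibitem{erickson} T. Erickson, \textit{The Lie structure in prime rings with involution}, J. Algebra 21 (1972), 523--534.

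\bibitem{fgr} A. Fern\'andez L\'opez, E. Garc\'{\i}a Rus, A. Rodr\'{\i}guez Palacios, \textit{A Zel'manov prime theorem for $JB^*$-algebras}, J. London Math. Soc. 46 (1992), 319--335.

\bibitem{fr} Y. Friedman, B. Russo, \textit{Structure of the predual of a $JBW^*$-triple}, J. Reine Angew. Math. 356 (1985), 67--89.

\bibitem{hkpp} J. Hamhalter, O. Kalenda, A. Peralta, H. Pfitzner, \textit{Grothendieck's inequalities for $JB^*$-triples: proof of the Barton-Friedman conjecture}, Trans. Amer. Math. Soc. 374 (2021), 1327--1350.

\bibitem{harpe} P. de la Harpe, \textit{Classical Banach-Lie algebras and Banach-Lie groups of operators in Hilbert space}, Lecture Notes in Math. 285, Springer, 1972.

\bibitem{kaup} W. Kaup, \textit{A Riemann mapping theorem for bounded symmetric domains in complex Banach spaces}, Math. Z. 183 (1983), 503--529.

\bibitem{lanski} C. Lanski, \textit{Commutation with skew elements in rings with involution}, Pacific J. Math. 83 (1979), 393--399.

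\bibitem{li} B. Li, \textit{Real operator algebras}, World Scientific, 2003.

\bibitem{neebloop} K.-H. Neeb, \textit{Semibounded unitary representations of double extensions of Hilbert-loop groups}, Ann. Inst. Fourier 64 (2014), 1823--1892. arXiv:1205.5201.

\bibitem{neebcones} K.-H. Neeb, \textit{A survey on invariant cones in infinite dimensional Lie algebras}, J. Lie Theory 30 (2020), 513--564.

\bibitem{neher} E. Neher, \textit{Generators and relations for 3-graded Lie algebras}, J. Algebra 155 (1993), 1--35.

\bibitem{robert} L. Robert, \textit{On the Lie ideals of $C^*$-algebras}, J. Operator Theory 75 (2016), 387--408.

\bibitem{schue1} J. Schue, \textit{Hilbert space methods in the theory of Lie algebras}, Trans. Amer. Math. Soc. 95 (1960), 69--80.

\bibitem{schue2} J. Schue, \textit{Cartan decompositions for $L^*$ algebras}, Trans. Amer. Math. Soc. 98 (1961), 334--349.

\bibitem{sinclair} A. Sinclair, \textit{The norm of a hermitian element in a Banach algebra}, Proc. Amer. Math. Soc. 28 (1971), 446--450.

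\bibitem{zelmanov} E. Zelmanov, \textit{Lie algebras with a finite grading}, Math. USSR-Sb. 52 (1985), 347--385.

\end{thebibliography}

\end{document}
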